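\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\step}[2]{\medskip\noindent{\tt Step~#1}: {\em #2}\par\noindent}

\title{Leray's plane exterior problem at large Reynolds number\\ with Navier's boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the steady Navier-Stokes system outside a smooth convex obstacle in the plane, with Navier's slip condition and any fixed smooth nonnegative friction coefficient, has a solution attaining the prescribed velocity at infinity at every sufficiently large Reynolds number. No symmetry is assumed. These solutions approach potential flows uniformly as the viscosity vanishes. An explicit equation selects the circulation, and we compute the lift and the drag to leading order.
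\end{abstract}

\section{Introduction}

Let $\mathcal O\subset\R^2$ be a bounded simply connected domain of class $\mathscr C^\infty$ and let $\Omega=\R^2\setminus\overline{\mathcal O}$. A steady flow of viscosity $\nu>0$ past $\mathcal O$ solves
\begin{equation}\tag{NS}
\left\{\begin{array}{rcll}
-\nu\Delta u+(u\cdot\nabla)u+\nabla p&=&0&\mbox{in }\Omega\\[3pt]
{\rm div}\,u&=&0&\mbox{in }\Omega\\[3pt]
u(x)&\to&e_1&\mbox{as }|x|\to\infty .
\end{array}\right.
\end{equation}
On the obstacle we impose Navier's conditions
\begin{equation}\tag{Nbc}
u\cdot n=0,\qquad 2(Du\,n)\cdot\tau=\alpha\,u\cdot\tau\qquad\mbox{on }\partial\Omega .
\end{equation}
Here $n$ is the unit normal pointing into $\Omega$, $\tau=n^\perp=(-n_2,n_1)$, $Du$ is the symmetric gradient, and the friction coefficient $\alpha\in\mathscr C^\infty(\partial\Omega)$ does not depend on $\nu$.

We follow Monniaux and Ouhabaz \cite{MO} in writing the equations in rotational form and (Nbc) as a Robin condition for the vorticity $\omega=\partial_1u_2-\partial_2u_1$:
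\begin{equation}\tag{RNS}
\left\{\begin{array}{ll}
-\nu\nabla^\perp\omega+\omega u^\perp+\nabla\Phi=0,\quad {\rm div}\,u=0&\mbox{in }\Omega\\[3pt]
u\cdot n=0,\quad \omega=\beta\,u\cdot\tau&\mbox{on }\partial\Omega .
\end{array}\right.
\end{equation}
In this system $\Phi=p+\frac12|u|^2$ and $\beta=\alpha+2\kappa$, where $\kappa$ is the curvature of $\partial\Omega$, nonnegative if $\mathcal O$ is convex.

We choose the unit of length so that $\overline{\mathcal O}$ has logarithmic capacity $1$. Let $U_\Gamma$ be the potential flow past $\mathcal O$ with velocity $e_1$ at infinity and circulation $\Gamma$. For $|\Gamma|<4\pi$ it vanishes at exactly two points, the front and rear stagnation points $P_0,P_1\in\partial\Omega$. For $x\in\partial\Omega$ let $d_\Gamma(x)=\int_x^{P_1}|U_\Gamma|\dd l$, the integral being taken along the boundary in the direction of the flow. Set
\begin{equation}\label{H}
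H(\Gamma)=\int_{\partial\Omega}\frac{\beta\,|U_\Gamma|\;U_\Gamma\cdot\tau}{\sqrt{d_\Gamma}}\dd l .
\end{equation}

\begin{theorem}\label{main}
Let $I\subset(-4\pi,4\pi)$ be a compact interval at whose endpoints $H$ has strictly opposite signs. Such an interval exists if $\beta\ge0$ and $\beta\not\equiv0$, hence for every convex obstacle and every $\alpha\ge0$. There are $\nu_0,C>0$ such that for all $\nu\in(0,\nu_0]$ the problem {\rm(NS), (Nbc)} has a smooth solution $(u_\nu,p_\nu)$ with $\nabla u_\nu\in L^2(\Omega)$, the limit at infinity being uniform. Its circulation $\Gamma_\nu$ on $\partial\Omega$ belongs to $I$, and
\begin{equation}\label{rate}
\|u_\nu-U_{\Gamma_\nu}\|_\infty\le C\nu^{1/4},\qquad\|\omega_\nu\|_\infty\le C,\qquad\lim_{\nu\to0}H(\Gamma_\nu)=0 .
\end{equation}
As $\nu\to0$, the force $\mathcal F=\int_{\partial\Omega}(2\nu Du_\nu-p_\nu)n\dd l$ on the obstacle satisfies
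\begin{equation}\label{force}
\mathcal F_1=\nu\int_{\partial\Omega}\beta|U_{\Gamma_\nu}|^2\dd l+o(\nu),\qquad\mathcal F_2=-\Gamma_\nu+o(1).
\end{equation}
\end{theorem}

The solvability of (NS) at large Reynolds number is a question which goes back to Leray \cite{Le33}; see also \cite{Yu03}. His method gives a solution with finite Dirichlet integral, but in the plane this integral does not control the limit at infinity. For the no-slip condition, Leray's solutions have a limit \cite{GW74,Am88,KPR19}. The prescribed limit is known to be attainable at small Reynolds number \cite{FS67,KR22}. The same difficulty affects weak solutions with slip conditions, for which we refer to \cite{Ko09}. The whole plane with a compactly supported force is treated in \cite{GKR23}. To our knowledge, Theorem~\ref{main} is the first existence theorem at large Reynolds number for a fixed plane obstacle which generates vorticity. It does not cover the no-slip condition or intermediate Reynolds numbers.

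The theorem is also an inviscid limit. With Navier's conditions this limit is well understood on finite time intervals \cite{CMR98,IS11,De26}, where the circulation is given by the initial data. Several features of the steady limit were predicted by formal arguments. Howarth \cite{Ho35} proposed to select the circulation by balancing the vorticity shed from the two sides of the body; this is the meaning of $H(\Gamma)=0$. The drag formula in \eqref{force} is the plane form of Levich's law \cite{Lev62,Mo63}. Harper \cite{Ha63} observed that the plane boundary layer is not a small perturbation at the rear stagnation point.

The idea we take from \cite{MO} is that in (RNS) the wall vorticity is a term of order zero in $u$. There it is combined with maximal regularity in time. Here we combine it with the maximum principle, which bounds $\omega$ independently of $\nu$ as long as $u$ stays near a potential flow. We then compute a Leray-Schauder degree near the potential flows. Two estimates keep the solutions in this neighbourhood. The first bounds the vorticity of the wake in weak $L^{3/2}$ by means of $\Phi$. The second prevents the birth of an eddy behind the obstacle.

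Section~\ref{s2} collects the tools. The vorticity is estimated in Section~\ref{s3}, and Section~\ref{s4} deals with the boundary layer and the rear stagnation point. We prove Theorem~\ref{main} in Section~\ref{s5}.

\section{Background material}\label{s2}

Let $\mathcal Z$ be the conformal map of $\Omega$ onto the exterior of the unit disc with $\mathcal Z(z)=z+O(1)$. It is bi-Lipschitz and smooth up to the boundary. With $\nabla^\perp=(-\partial_2,\partial_1)$, we have
$$
\mathcal W=\mathcal Z+\frac1{\mathcal Z}-\frac{i\Gamma}{2\pi}\log\mathcal Z,\qquad
\psi_\Gamma=-{\rm Im}\,\mathcal W,\qquad U_\Gamma=\nabla{\rm Re}\,\mathcal W=\nabla^\perp\psi_\Gamma .
$$

\begin{lemma}\label{signH}
The function $H$ is continuous on $(-4\pi,4\pi)$. If $\beta\ge0$ and $\beta\not\equiv0$, it is positive near $4\pi$ and negative near $-4\pi$.
\end{lemma}

\begin{proof}
Parametrize $\partial\Omega$ by $\mathcal Z=e^{i\vartheta}$ and put $V=\frac\Gamma{2\pi}-2\sin\vartheta$. Then
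$H=\int\beta|\mathcal Z'|\,V|V|\,d_\Gamma^{-1/2}\dd\vartheta$. Since $V$ vanishes at $P_1$ and $|V'|\le2$, we have $V^2\le4d_\Gamma\le32\pi$. So the integrand is bounded, and continuity follows by dominated convergence. As $\Gamma\to\pm4\pi$, $\pm V$ tends to a function which is positive almost everywhere. This gives the signs.
\end{proof}

From now on $\Gamma\in I$ and we write $U=U_\Gamma$. Constants $c,C>0$ depend only on $\mathcal O$, $\beta$ and $I$, unless a subscript indicates otherwise.

The potential $\mathcal W$ maps each of the sets $\Omega^\pm=\{\pm\psi_\Gamma>0\}$ conformally onto a half-plane. Let $\varphi^\pm$ be the potential of $U$ on $\Omega^\pm$ which vanishes at $P_0$, and let $S^\pm=\varphi^\pm(P_1)$. Choose smooth functions $G^\pm$ with positive derivative, equal to $s$ for $s\le c$ and to $s-S^\pm+1$ for $s\ge S^\pm-c$. The functions $G^\pm(\varphi^\pm)$ fit together into a smooth function $\ell$ on $\overline\Omega$. It satisfies $\ell(P_j)=j$, the functions $\ell-x_1$ and $\nabla^2\ell$ are bounded, and
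\begin{equation}\label{ell}
\nabla\ell=mU,\qquad c\le m\le C,\qquad m=1\ \mbox{ on }\{\ell\le c\}\cup\{\ell\ge1-c\}.
\end{equation}
Put $r(x)=\min_j|x-P_j|$ and $\lambda=\min_j|\ell-j|$. The $P_j$ are simple critical points of $\mathcal W$, whose Jacobian is $|U|^2$. Hence, on any fixed bounded part of $\Omega$,
\begin{equation}\label{geom}
|U|\simeq r,\qquad\lambda+|\psi_\Gamma|\simeq r^2,\qquad\int_{\{\lambda<s\}}|U|^2\le Cs .
\end{equation}

We next define the boundary layer profiles. For $0\le s\le S^\pm$ let $b^\pm(s)$ be the value of $\beta U\cdot\tau$ at the point of $\partial\Omega\cap\partial\Omega^\pm$ where $\varphi^\pm=s$, and let $b^\pm(s)=0$ for $s<0$. These functions are bounded in $\mathscr C^{1/2}$ and vanish at $0$ and $S^\pm$. For $s\le S^\pm$ and $z>0$ set
$$
W^\pm(s,z)=\int_0^\infty b^\pm(s-t)\,\frac{z\,e^{-z^2/4t}}{2\sqrt\pi\,t^{3/2}}\dd t .
$$
Then $\partial_sW^\pm=\partial_z^2W^\pm$, $W^\pm(s,0)=b^\pm(s)$, and $W^\pm=0$ for $s\le0$. The functions $W^\pm$ have a modulus of continuity independent of $\Gamma$, and Gaussian decay in $z$. Their derivatives are bounded on $\{z\ge a\}$ for each $a>0$. Define $F_\Gamma$ on $\R$ by $F_\Gamma(\pm z)=W^\pm(S^\pm,z)$ for $z\ge0$. Since $|b^\pm(S^\pm-t)|\le C\sqrt t$, the formula gives
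\begin{equation}\label{F}
F_\Gamma(0)=0,\qquad|F_\Gamma'(z)|\le C\min\Bigl\{\log\Bigl(2+\frac1{|z|}\Bigr),\frac1{z^2}\Bigr\}.
\end{equation}
Integrating the kernel in $z$, we also find
\begin{equation}\label{mass}
\int_\R F_\Gamma=\pi^{-1/2}H(\Gamma).
\end{equation}

For $f\in L^{7/4}\cap L^\infty(\Omega)$ we use the Biot-Savart operator (see \cite{ILL03})
$$
\mathcal Bf(x)=\frac1{2\pi}\int_\Omega\nabla_x^\perp\log\frac{|\zeta-\eta|\,|\zeta|}{|\zeta\bar\eta-1|}\,f(y)\dd y,\qquad\zeta=\mathcal Z(x),\ \eta=\mathcal Z(y).
$$
The field $\mathcal Bf$ is divergence free, has curl $f$, and is tangent to $\partial\Omega$ with zero circulation there. Since $|\zeta\bar\eta-1|\ge|\zeta-\eta|$, its kernel is bounded by $C/|x-y|$. Therefore
\begin{equation}\label{BS}
|\mathcal Bf(x)|\le C\int_\Omega\frac{|f(y)|}{|x-y|}\dd y\le C\int_0^\infty|\{|f|>s\}|^{1/2}\dd s,
\end{equation}
and $\mathcal Bf$ tends to zero uniformly at infinity, by H\"older's inequality.

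Besides standard elliptic theory, we shall use four known results.
\begin{itemize}
\item[$(i)$] If $u$ is bounded and divergence free on a bounded open set $D\subset\R^2$, $u\cdot\nabla v-\nu\Delta v\le1$ in $D$ and $v\le0$ on $\partial D$, then $v\le C|D|/\nu$ with an absolute constant. This is Stampacchia's estimate, from which the drift drops out; see \cite{BKNR10}.
\item[$(ii)$] If $u\in W^{1,1}_{\rm loc}$ is divergence free, $w$ is bounded and ${\rm div}(uw)=0$, then ${\rm div}(uw^2)=0$ \cite{DL89}.
\item[$(iii)$] The critical values of a function of two variables in $W^{2,p}_{\rm loc}$, $p>2$, form a null set \cite{dP01}.
\item[$(iv)$] A solution of (NS) with finite Dirichlet integral and uniform limit $e_1$ has the asymptotic behaviour of the Oseen fundamental solution \cite{Sa99}, \cite[Ch.~XII]{Ga11}. We only need that $u-e_1$ and $p$ belong to $L^4$ near infinity, after adding a constant to $p$.
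\end{itemize}

\section{The vorticity equation with Robin boundary conditions}\label{s3}

Fix $R_0$ such that $\overline{\mathcal O}\subset B_{R_0}$ and $|U-e_1|\le\frac18$ outside $B_{R_0}$. Let $u=U+\mathcal Bf$, where $f$ is bounded with bounded support, and suppose that
$$
\delta:=\|u-U\|_\infty\le\tfrac18 .
$$
We write $u=\nabla^\perp\psi$ with $\psi=0$ on $\partial\Omega$, and
$$
L=u\cdot\nabla-\nu\Delta,\qquad\Psi=\psi/\sqrt\nu,\qquad M=\|\beta\|_\infty\bigl(1+\sup_{\Gamma\in I}\|U_\Gamma\|_\infty\bigr).
$$

\begin{lemma}\label{linear}
There is a unique $\omega\in\mathscr C(\overline\Omega)\cap\mathscr C^2(\Omega)$ such that $L\omega=0$ in $\Omega$, $\omega=\beta u\cdot\tau$ on $\partial\Omega$ and
\begin{equation}\label{exp}
|\omega|\le M\min\bigl\{1,e^{(x_1-|x_2|+2R_0)/4\nu}\bigr\}.
\end{equation}
\end{lemma}

\begin{proof}
Outside $B_{R_0}$ the functions $e^{(x_1\pm x_2)/4\nu}$ and $e^{x_1/4\nu}$ are supersolutions. We solve the problem in large discs with zero data on the outer circle. The maximum principle gives \eqref{exp}, and we pass to the limit. If $v$ is the difference of two solutions, then $v\le\max_{\overline{\Omega\cap B_{R_0}}}v_++\eta e^{x_1/4\nu}$ for every $\eta>0$. A positive supremum of $v$ would thus be attained, against the strong maximum principle. The same holds for $-v$.
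\end{proof}

The flux
$$
J=\int_{|x|=R_0}(\omega u-\nu\nabla\omega)\cdot\frac x{|x|}\dd l
$$
does not depend on the contour around $\mathcal O$. It vanishes exactly when there is a single-valued function $\Phi$ with
\begin{equation}\label{Phi}
\nabla\Phi=\omega\nabla\psi+\nu\nabla^\perp\omega .
\end{equation}
Since $u^\perp=-\nabla\psi$, this is the first equation of (RNS).

Fix $\ell_*\ge2$ with $\ell<\ell_*$ on $\{x_1\le R_0\}$. By \eqref{exp} we can fix $R_1$ so large that
\begin{equation}\label{small}
|\omega|\le Me^{-|x|/16\nu}\quad\mbox{on }\{\ell\le\ell_*+1\}\setminus B_{R_1},
\end{equation}
and that $|\psi|\ge1$ on $\{0\le\ell\le\ell_*+1\}\setminus B_{R_1}$. In the integrals below, the region in \eqref{small} contributes $O(e^{-c/\nu})$, and we leave it out. Let $\Omega_1=\Omega\cap B_{R_1}\cap\{\ell<\ell_*\}$.

We call $(u,\omega)$ an {\em approximate solution} if, in addition,
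\begin{equation}\label{approx}
u=U_\Gamma+\mathcal B(\theta\omega),\qquad\theta=t^2\,{\bf1}_{B_R},\qquad0\le t\le1,\quad R\ge2R_1 .
\end{equation}
All our estimates, including the terms $o(1)$ as $\nu\to0$, will be uniform in $t$, $R$ and $\Gamma$. For an approximate solution $|\Delta\psi|\le M$. Elliptic estimates in the variable $x/\nu$ bound successively $u$ and $\omega$ in $\mathscr C^{1/2}$, then $u$ and $\omega$ in $\mathscr C^{1,1/2}$. Thus, for $\nu\le1$,
\begin{equation}\label{Sch}
\nu|\nabla\omega|+\nu^{3/2}[\nabla u]_{\mathscr C^{1/2}}\le C\quad\mbox{on }\overline{\Omega\cap B_{R_1}} .
\end{equation}
We also have, for $a>0$ and $\delta\le\rho\le2R_1$,
\begin{equation}\label{strip}
\int_{B(P_j,\rho)\cap\{|\psi|<a\}}|u|^2\le Ca\rho^2 .
\end{equation}
To see this, multiply $\Delta\psi$ by $\max(-a,\min(a,\psi))$ and by a cutoff supported in $B(P_j,2\rho)$, where $|u|\le C\rho$, and integrate by parts.

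The next comparison lemma says that information does not travel upstream. It allows $u$ to have closed streamlines in the set $\{\Lambda\le1\}$.

\begin{lemma}\label{barrier}
Let $D\subset\Omega\cap B_{R_1}$ be open and let $\Lambda\in\mathscr C^1(\overline D)\cap W^{2,2}_{\rm loc}(D)$ satisfy $|\nabla\Lambda|+|\Delta\Lambda|\le\nu^{-1}$ and
$$
L\Lambda\ge\nu^{3/4}|\nabla\Lambda|^2\quad\mbox{on }\{1<\Lambda<2\}.
$$
Suppose that $Lv\le0$ and $v\le2M$ in $D$, and that $v\le0$ on $\partial D\cap\{\Lambda\le2\}$. If $\nu$ is small, then $v\le\nu$ on $\{\Lambda\le1\}$.
\end{lemma}

\begin{proof}
Let $k=\nu^{-1/4}$ and $b=2Me^{k(\Lambda-2)}$. Then $Lb=kb\,(L\Lambda-\nu k|\nabla\Lambda|^2)$. This is nonnegative on $\{1<\Lambda<2\}$, while $b+|Lb|\le\nu^3$ on $\{\Lambda\le1\}$. Apply $(i)$ to $v-b$ on $D\cap\{\Lambda<2\}$.
\end{proof}

\begin{lemma}\label{near}
There is $C_1$ such that every approximate solution with $\delta$ and $\nu$ small satisfies, for $\rho\ge\rho_0:=C_1(\delta+\nu^{1/4})$,
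\begin{align}
|\omega|&\le C\rho\quad\mbox{on }\{\ell\le\rho^2\},\label{front}\\
\int_{A_\rho}|\omega|&\le C\sqrt\nu,\qquad A_\rho=\Omega_1\cap\{\rho\le r\le2\rho\}.\label{L1}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{ell}, $u\cdot\nabla\ell\ge c|U|^2$ wherever $|U|\ge2\delta$.

For \eqref{front} we may assume that $\rho$ is small. On $\{\rho^2<\ell<2\rho^2\}$ we then have $\Delta\ell=0$ and $|U|\ge c\rho\ge2\delta$. On $\partial\Omega\cap\{\ell\le2\rho^2\}$ the Robin condition gives $|\omega|\le C\rho$. In view of \eqref{small}, Lemma~\ref{barrier} applies in $\Omega\cap B_{R_1}$ with $\Lambda=\ell/\rho^2$ and $v=\pm\omega-C\rho$.

For \eqref{L1}, note that $|\psi-\psi_\Gamma|\le C\delta r$ in $B_{R_1}$. By \eqref{geom}, if $C_1$ is large, there is $c_1>0$ such that
$$
\max(\lambda,|\psi|)\ge2c_1\rho^2\ \mbox{ on }A_\rho,\qquad\max(\lambda,|\psi|)<c_1\rho^2\ \mbox{ on }\{|U|\le2\delta\},
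$$
and $c_1\rho^2\ge\sqrt\nu$. Let $\chi\ge0$ be smooth, equal to $0$ on $[-1,1]$ and to $1$ outside $[-2,2]$. Let $Z$ be nonincreasing, with $0\le Z\le C$ and $Z(\ell)=0$ for $\ell\ge\ell_*+1$. Assume that $|Z'|\le C\rho^{-2}$, $|Z''|\le C\rho^{-4}$, and that $Z'(\ell)$ is supported in $\{\lambda\le C\rho^2\}$. We test Kato's inequality $L|\omega|\le0$ with $\chi(\psi/a)Z(\ell)$, where $a\ge\sqrt\nu$. This function vanishes near $\partial\Omega$, and $u\cdot\nabla\psi=0$. Using \eqref{strip} and \eqref{geom}, we get
$$
\int|\omega|\,\chi(\psi/a)\,|Z'(\ell)|\,u\cdot\nabla\ell
\le\nu\int|\omega|\,\bigl|\Delta\bigl(\chi(\psi/a)Z(\ell)\bigr)\bigr|
\le C\nu\Bigl(\frac1a+\frac1{\rho\sqrt a}+\frac1{\rho^2}\Bigr)\le C\sqrt\nu .
$$
We make two choices. First, take $a=c_1\rho^2$ and $|Z'(\ell)|\ge\rho^{-2}$ on $A_\rho$. Second, take $a=\sqrt\nu$, $Z'(\ell)=0$ on $\{\lambda\le c_1\rho^2\}$ and $|Z'(\ell)|\ge\rho^{-2}$ on $A_\rho\cap\{\lambda\ge2c_1\rho^2\}$. In both cases the integrand on the left vanishes on $\{|U|\le2\delta\}$ and is nonnegative elsewhere. Together they bound the integral of $|\omega|$ over $A_\rho\cap\{|\psi|\ge2\sqrt\nu\}$. The rest of $A_\rho$ has area at most $C\sqrt\nu$, by \eqref{strip}.
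\end{proof}

We turn to the wake. The estimate of level sets which starts the next proof comes from the $L^1$ theory of elliptic and parabolic equations \cite{BG89}.

\begin{proposition}\label{wake}
Let $(u,\omega)$ be an approximate solution with $\nu\le1$, $J=0$ and $\int\theta\omega^2\le1$. Let $\Pi=\{x_1>R_0\}$. Then
\begin{equation}\label{weak}
|\Pi\cap\{|\omega|>s\}|\le C\sqrt\nu\,s^{-3/2}\qquad\mbox{for all }s>0 .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{Phi}, \eqref{exp} and interior estimates, $|\nabla\Phi|\le C_\nu\min\{1,e^{(x_1-|x_2|)/4\nu}\}$. We normalize $\Phi$ to vanish as $x_1\to-\infty$. It then decays exponentially on each set $\{x_1\le s\}$, and $m(s)=\int|\Phi(s,x_2)|\dd x_2$ grows at most polynomially. From \eqref{Phi} and \eqref{Sch},
$$
L\Phi=-\nu\theta\omega^2\ \mbox{ in }\Omega,\qquad|\partial_n\Phi|\le C\ \mbox{ on }\partial\Omega .
$$
For $a>0$ let $h(z)=\int_0^z\max(-1,\min(1,y/a))\dd y$, and for $s\ge R_0$ put
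$$
m_a(s)=\int h(\Phi(s,x_2))\dd x_2,\qquad E_a(s)=\frac1a\int_{\{x_1<s,\ |\Phi|<a\}}|\nabla\Phi|^2 .
$$
Multiply the equation by $h'(\Phi)$ and integrate over $\Omega\cap\{x_1<s\}$. As $u_1\ge\frac34$ in $\Pi$, we obtain
$\nu E_a+\frac34m_a-\nu m_a'\le C\nu$.
We multiply by $e^{-3s/4\nu}$ and integrate up to infinity. Since $E_a$ is nondecreasing, this yields $E_a\le C$ and $m_a\le C\nu$. Hence
\begin{equation}\label{levels}
\int_{\{|\Phi|<a\}}|\nabla\Phi|^2\le Ca,\qquad m(s)\le C\nu\quad(s\ge R_0).
\end{equation}

Consider a vertical line in $\Pi$ on which $|\Phi|$ exceeds $a$ somewhere. The part of this line where $a/2<|\Phi|<a$ has length at most $C\nu/a$, and the variation of $\Phi$ on that part is at least $a/2$. The integral of $|\partial_2\Phi|^2$ over it is therefore at least $ca^3/\nu$. By \eqref{levels}, the abscissae of such lines have measure at most $C\nu/a^2$. So $|\Pi\cap\{|\Phi|>a\}|\le C\nu^2/a^3$. Taking $a=\sqrt{\nu s}$, we find
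$$
|\Pi\cap\{|\nabla\Phi|>s\}|\le Cas^{-2}+C\nu^2a^{-3}\le C\sqrt\nu\,s^{-3/2}.
$$
Finally, \eqref{Phi} gives $\nu\partial_1\omega-u_1\omega=\partial_2\Phi$. Since $\omega$ is bounded,
$$
|\omega(x)|\le\frac1\nu\int_0^\infty e^{-3y/4\nu}\,|\partial_2\Phi(x_1+y,x_2)|\dd y\qquad\mbox{in }\Pi .
$$
Minkowski's inequality in the normable space $L^{3/2,\infty}(\Pi)$ proves \eqref{weak}.
\end{proof}

\section{The boundary layer and the rear stagnation point}\label{s4}

Near $P_1$ we use the conformal coordinate $\xi=\xi_1+i\xi_2$ defined by
$$
\mathcal W-\mathcal W(P_1)=\tfrac12\sqrt\nu\,\xi^2,\qquad|\xi|\le c_0\nu^{-1/4},
$$
where $c_0$ is small and fixed, and the fluid lies in $\{\xi_1>0\}$. Thus $|x-P_1|\simeq\nu^{1/4}|\xi|$, and
$$
\psi_\Gamma=-\sqrt\nu\,\xi_1\xi_2,\qquad\ell=1+\sqrt\nu\,q,\qquad q=\tfrac12(\xi_1^2-\xi_2^2).
$$
For $\sigma>0$, an approximate solution is called {\em $\sigma$-admissible} if $J=0$, $\int\theta\omega^2\le1$ and
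\begin{equation}\label{mono}
\partial_{\xi_2}\Psi\le\sigma(1+|\xi|)\qquad\mbox{for }\xi_1\ge0,\ |\xi|\le c_0\nu^{-1/4}.
\end{equation}
This condition says that, up to a small error, the fluid near $P_1$ moves away from the wall.

\begin{proposition}\label{sup}
There are $\epsilon\in(0,\frac18)$, $\sigma_0>0$ and $C_*$ such that every $\sigma_0$-admissible solution with $\delta\le\epsilon$ and $\nu$ small satisfies
\begin{equation}\label{delta}
\delta\le C_*\nu^{1/4},\qquad\int_\Omega\bigl(|\omega|^{7/4}+\omega^2\bigr)\le C\sqrt\nu\,\log\frac1\nu .
\end{equation}
\end{proposition}

\begin{proof}
The second bound follows from the first, together with \eqref{exp}, \eqref{L1} and \eqref{weak}. If the first were false, there would be a sequence of $\sigma$-admissible solutions along which $\sigma,\delta,\nu\to0$ and $\delta/\nu^{1/4}\to\infty$.

We split $\omega$ in $u-U=\mathcal B(\theta\omega)$ and use \eqref{BS}. By \eqref{weak}, the part in $\Pi$ contributes at most $C\nu^{1/4}\int_0^Ms^{-3/4}\dd s$. Now fix $x$ and consider the sets $A_\rho$ with $\rho=2^i\rho_0$, $i\ge0$. By \eqref{L1}, those for which $r(x)\notin[\rho/2,4\rho]$ contribute at most $C\sqrt\nu/\rho$ each. The others, at most four, contribute at most $C\nu^{1/4}$ each. By \eqref{front}, the ball $B(P_0,\rho_0)$ contributes at most $C\delta^2$. Hence
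\begin{equation}\label{v}
v:=\delta^{-1}\mathcal B\bigl(\theta\omega{\bf1}_{B(P_1,\rho_0)}\bigr)\quad\mbox{satisfies}\quad\|v\|_\infty\to1 .
\end{equation}

Rescale by $y=(x-P_1)/\delta$, and rotate so that the domain converges to $\{y_1>0\}$. Along a subsequence, $\theta\omega$ converges weakly-$*$ to some $w$, and $u/\delta$ converges locally uniformly to a divergence free field $\hat u\in W^{1,2}_{\rm loc}$ with curl $w$. By \eqref{L1}, $w$ has bounded support. The rescaled viscosity is $\nu/\delta^2\to0$, so ${\rm div}(\hat uw)=0$. From \eqref{mono} we get $\hat u_1\ge0$.

By $(ii)$, ${\rm div}(\hat uw^2)=0$. Testing with $y_1$ gives $\int\hat u_1w^2=0$, so $\hat u_1w^2=0$. Then $\partial_2(\hat u_2w^2)=0$, and $\hat u_2w^2=0$ because the support is bounded. Thus $\hat u$, and hence $\nabla\hat u$, vanishes almost everywhere on $\{w\ne0\}$. This means that $w=0$.

In the variable $y$ the fields $v$ are locally equicontinuous and bounded by $C/(1+|y|)$. Any limit is divergence free, curl free, tangent to $\{y_1=0\}$ and zero at infinity, so it vanishes. This contradicts \eqref{v}.
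\end{proof}

The next proposition does not require $J=0$.

\begin{proposition}\label{layer}
For approximate solutions with $\delta\le C_*\nu^{1/4}$ the following holds.
\begin{enumerate}
\item For each $\eta>0$ there is $N$ such that, if $\nu$ is small,
\begin{equation}\label{BL}
|\omega-W^\pm(\varphi^\pm,|\Psi|)|\le\eta\quad\mbox{on }\Omega^\pm\cap\{\ell\le1-N\sqrt\nu\}.
\end{equation}
\item As $\nu\to0$, $\ J=\sqrt{\nu/\pi}\,\bigl(H(\Gamma)+o(1)\bigr)$.
\end{enumerate}
\end{proposition}

\begin{proof}
1. We treat $\Omega^+$, drop the superscript, and prove the bound with $C\eta$ in place of $\eta$. On $\{\ell\le\eta^2\}$ both terms are $O(\eta)$, by \eqref{front}. Outside $B_{R_1}$ both are $o(1)$. Let
$$
D=\Omega^+\cap B_{R_1}\cap\{\eta^2<\ell<1-\tfrac13N\sqrt\nu\}.
$$
For $N$ large and $\nu$ small we have $|U|^2\ge cN\sqrt\nu\ge4\delta^2$ in $D$. In particular $\psi$ increases from the wall along the lines $\{\varphi={\rm const}\}$, so $\psi>0$ in $D$.

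Choose $a>0$ with $|W(s,z+a)-W(s,z)|\le\eta$, and put $\widetilde W=W(\varphi,\Psi+a)$. Since $W$ solves the heat equation, $\Delta\varphi=0$ and $|\Delta\psi|\le M$,
$$
|L\widetilde W|\le|\partial_sW|\,\bigl|u\cdot U-|u|^2\bigr|+C_a\sqrt\nu\le C_a\bigl(\delta|U|+\sqrt\nu\bigr).
$$
For $N$ large this is at most $\frac\eta2|U|^2\le L(\eta\varphi)$. Hence $v=\pm(\omega-\widetilde W)-\eta\varphi-C\eta$ is a subsolution in $D$. It is nonpositive on $\partial D$, except possibly where $\ell=1-\frac13N\sqrt\nu$. We conclude by Lemma~\ref{barrier} with $\Lambda=3+2(\ell-1)/(N\sqrt\nu)$.

\medskip\noindent
2. Let $\chi$ be smooth, even, supported in $(-a,a)$ and equal to $1$ near $0$, with $0\le\chi\le1$. For a small $\rho>0$, let $Z$ decrease from $1$ to $0$ on $[1+\rho^2,1+2\rho^2]$, with $|Z'|\le C\rho^{-2}$. The function $\phi=\chi(\Psi)Z(\ell)$ equals $1$ near $\partial\Omega$, so
$$
J=-\nu\int_{\partial\Omega}\partial_n\omega=-\int_\Omega\omega\,(u\cdot\nabla\phi+\nu\Delta\phi).
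$$
We let $\nu\to0$ with $\chi$ and $\rho$ fixed. The term $u\cdot\nabla\phi$ is supported in $B(P_1,C\rho)\cap\{|\Psi|<a\}$ and is bounded by $C\rho^{-2}|u|^2$. By \eqref{strip} it contributes $O(a\sqrt\nu)$. The area of $B_{R_1}\cap\{|\Psi|<a\}$ tends to zero. Therefore
$$
\frac J{\sqrt\nu}=-\frac1{\sqrt\nu}\int\omega\,Z(\ell)\,\chi''(\Psi)\,|u|^2+O(a)+o(1).
$$
By \eqref{front} and \eqref{strip}, the regions $\{\ell\le\rho^2\}$ and $\{\ell\ge1-\rho^2\}$ contribute at most $C_\chi\rho$. In between we use the variables $(\varphi^\pm,|\Psi|)$, whose Jacobian is $u\cdot U/\sqrt\nu$, and apply \eqref{BL}. Letting $\nu\to0$ and then $\rho\to0$, we obtain, up to $O(a)$, the value
$$
-\sum_\pm\int_0^{S^\pm}\!\!\int_0^\infty W^\pm\chi''\dd z\dd s=\int_\R(1-\chi)F_\Gamma .
$$
It remains to let $a\to0$ and to use \eqref{mass}.
\end{proof}

We must still show that equality cannot occur in \eqref{mono}. Take a sequence of $\sigma_0$-admissible solutions with $\delta_k\le\epsilon$ and $\nu_k\to0$. In the coordinate $\xi$ we have $\Delta\Psi_k=\mu_k\omega_k$, where $\mu_k=t_k^2\nu_k^{-1/2}|{\rm d}x/{\rm d}\xi|^2$. Along a subsequence, $\mu_k$ converges locally uniformly to a constant $\mu\in[0,C]$, $F_{\Gamma_k}$ converges uniformly to a function $F$ satisfying \eqref{F}, $\omega_k\rightharpoonup w$ weakly-$*$, and $\Psi_k\to\Psi$ in $\mathscr C^1_{\rm loc}(\{\xi_1\ge0\})$. We call $(\Psi,w,F,\mu)$ an {\em inner limit}. Until the end of this section, derivatives are taken with respect to $\xi$ unless we indicate otherwise. By \eqref{delta},
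\begin{equation}\label{inner}
\Delta\Psi=\mu w,\qquad|w|\le M,\qquad\Psi(0,\cdot)=0,\qquad|\nabla(\Psi+\xi_1\xi_2)|\le C .
\end{equation}

It follows that $\nabla^\perp\Psi\cdot\nabla q\ge|\xi|^2-C|\xi|$. Consequently all critical points and all closed regular level curves of $\Psi$ lie in a fixed ball; for a closed curve, look at the points where $q$ is extremal. Moreover, for $N$ large, $\Psi$ is strictly monotone along each branch of $\{q=\pm N\}$. It takes each nonzero value exactly once on $\{q=-N\}$ and exactly once on $\{q=N\}$. So a regular level $\{\Psi=z\}$ with $z\ne0$ consists of one curve running from infinity to infinity and finitely many closed curves. We call $z\neq0$ {\em simple} if it is a regular value and there is no closed curve.

\begin{lemma}\label{tube}
If $z_1<z_2$ are simple values of an inner limit, then
$$
\min_{[z_1,z_2]}F\le w\le\max_{[z_1,z_2]}F\quad\mbox{a.e. on }\{z_1<\Psi<z_2\}.
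$$
\end{lemma}

\begin{proof}
We prove the upper bound; the lower one is obtained in the same way. Fix $\eta>0$, and take $N$ as in \eqref{BL} or larger. The sets $\{\Psi=z_i,\ |q|\le N\}$ are two disjoint compact $\mathscr C^1$ arcs without critical points. Extending and smoothing their arclength, we find a smooth $T$ with $0\le T\le\frac12$ and $\nabla^\perp\Psi\cdot\nabla T>0$ on both arcs.

Let $\chi$ be smooth, zero on $[z_1,z_2]$, positive elsewhere, and at least $3$ outside $(z_1-a,z_2+a)$. Let $Z$ be smooth, zero on $(-\infty,N/2]$, with $Z'>0$ beyond $N/2$ and $Z(N)\ge3$. Let $D$ be the intersection of $\{\xi_1>0,\ |q|<N\}$ with a ball containing the compact set $\{z_1-1\le\Psi\le z_2+1,\ |q|\le N\}$ in its interior. Put
$$
\Lambda=\chi(\Psi_k)+Z(q)+\epsilon'T,\qquad0<\epsilon'<1 .
$$
At a point where $1<\Lambda<2$, either $Z(q)\ge\frac12$ or $0<\chi(\Psi_k)<2$. In the second case the point is close to one of the two arcs, if $a$ is small and $k$ is large. For $a$ and $\epsilon'$ small, we therefore have $\nabla^\perp\Psi_k\cdot\nabla\Lambda\ge c'>0$ on $\{1<\Lambda<2\}$, with $c'$ independent of large $k$. Also $\nabla\Lambda$ and $\Delta\Lambda$ are bounded uniformly in $k$. In the variable $x$ this means that $L\Lambda$ has a positive lower bound on this set, while $|\nabla_x\Lambda|^2+|\Delta_x\Lambda|=O(\nu_k^{-1/2})$. So Lemma~\ref{barrier} applies.

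The set $\partial D\cap\{\Lambda\le2\}$ has a part in $\{q=-N\}$. There \eqref{BL} gives $\omega_k\le\max_{[z_1,z_2]}F+2\eta$ for $a$ small and $k$ large. It meets the wall only if $z_1<0<z_2$, and on that part $\omega_k\to0=F(0)$ uniformly. Hence $w\le\max_{[z_1,z_2]}F+2\eta$ on $\{z_1<\Psi<z_2,\ |q|<N/2\}$. Let $N\to\infty$ and $\eta\to0$.
\end{proof}

\begin{proposition}\label{strict}
There is $\sigma\in(0,\sigma_0]$ such that the inequality \eqref{mono} is strict everywhere, for every $\sigma$-admissible solution with $\delta\le\epsilon$ and $\nu$ small.
\end{proposition}

\begin{proof}
By \eqref{delta}, equality in \eqref{mono} is possible only for $|\xi|\le C/\sigma$. If the statement fails, there are thus $\sigma_j\to0$ and inner limits $(\Psi^j,w^j,F^j,\mu^j)$ such that
\begin{equation}\label{touch}
\partial_2\Psi^j\le\sigma_j(1+|\xi|),\quad\mbox{with equality at some point.}
\end{equation}
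A subsequence converges to some $(\Psi,w,F,\mu)$, which is an inner limit by a diagonal argument and satisfies $\partial_2\Psi\le0$. By \eqref{inner} we can fix $A\ge1$ such that $-\partial_2\Psi\ge1$ and $-\partial_2\Psi^j\ge1$ for $\xi_1\ge A$.

\step1{We have $\Delta\Psi=\mu F(\Psi)$, with $\partial_2\Psi<0$ for $\xi_1>0$ and $\partial_1\partial_2\Psi<0$ for $\xi_1=0$.}
A function which is monotone in $\xi_2$ has no closed regular level curve. By $(iii)$ the simple values are dense, and Lemma~\ref{tube} gives $w=F(\Psi)$. In particular $\Psi$ is locally $\mathscr C^{2,1/2}$ up to the wall.

Since $F'$ may be unbounded, some care is needed in differentiating the equation. For small $h>0$ let $d=\Psi(\xi_1,\xi_2)-\Psi(\xi_1,\xi_2+h)\ge0$. In the strip $0<\xi_1<A$ the function $d$ is bounded. By \eqref{F},
$$
\Delta d\le Cd\log(2+1/d)\le K^2(d+h^3),\qquad K^2=C\log(1/h).
$$
Moreover $d=0$ for $\xi_1=0$ and $d\ge h$ for $\xi_1=A$. The maximum principle gives
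$$
d+h^3\ge\frac{h\sinh K\xi_1+h^3\sinh K(A-\xi_1)}{\sinh KA}\ge2hK\xi_1e^{-KA}+h^3(1-2K\xi_1).
$$
So $d\ge\xi_1h^2$ for all $h\le h_0$. If $y(\xi_1)$ denotes the zero of $\Psi(\xi_1,\cdot)$, it follows that
$|\Psi|\ge\xi_1\min\{h_0,|\xi_2-y(\xi_1)|\}^2$ in the strip, while $|\Psi|\ge|\xi_2-y(\xi_1)|$ beyond it. By \eqref{F}, $F'(\Psi)$ is locally in $L^p$ up to the wall, for all $p<\infty$.

Hence $v=-\partial_2\Psi\ge0$ solves $\Delta v=\mu F'(\Psi)v$, vanishes on the wall, and is not identically zero. The strong maximum principle and Hopf's lemma hold for potentials in $L^p$ with $p>2$, as one sees by dividing locally by a positive $\mathscr C^1$ solution. They give the two strict inequalities.

\step2{For large $j$, we have $\Delta\Psi^j=\mu^jF^j(\Psi^j)$.}
By Step~1 and \eqref{inner}, $\Psi$ has exactly one critical point $\xi^0$. It lies on the wall and is nondegenerate. The critical points of $\Psi^j$ therefore converge to $\xi^0$, and the maximum $b_j$ of $|\Psi^j|$ over them tends to zero.

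The number of closed curves in $\{\Psi^j=z\}$ is locally constant for $|z|>b_j$, and it is zero for large $|z|$. So all values $|z|>b_j$ are simple. By Lemma~\ref{tube} and \eqref{F}, the function $f_j=w^j-F^j(\Psi^j)$ vanishes on $\{|\Psi^j|>b_j\}$ and satisfies $|f_j|\le C\sqrt{b_j}$. It is thus enough to prove that $b_j=0$.

Let $B$ be the unit half-disc centred at $\xi^0$, and let $\Theta_j$ be the Dirichlet Green potential in the half-plane with $\Delta\Theta_j=\mu^jf_j{\bf1}_B$. Then
$$
E_j:=\|\nabla\Theta_j\|_\infty\le C\sqrt{b_j}\;|B\cap\{|\Psi^j|\le b_j\}|^{1/2}=o(1)\sqrt{b_j},
$$
because $\{\Psi=0\}$ is a null set. The functions $\Psi^j-\Theta_j$ vanish on the wall, and their Laplacians $\mu^jF^j(\Psi^j)$ are bounded in $\mathscr C^{1/2}(B)$. They therefore converge to $\Psi$ in $\mathscr C^2$ near $\xi^0$. So there are points $\xi^j$ on the wall such that $|\nabla(\Psi^j-\Theta_j)|\simeq|\xi-\xi^j|$ in a fixed neighbourhood of $\xi^0$, with constants independent of $j$.

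Every critical point of $\Psi^j$ thus lies within $O(E_j)$ of $\xi^j$. In that region $|\nabla\Psi^j|=O(E_j)$, and $\Psi^j(\xi^j)=0$. We conclude that $b_j=O(E_j^2)=o(1)\,b_j$, so $b_j=0$ for large $j$.

\step3{For large $j$, we have $\partial_2\Psi^j\le0$, which contradicts \eqref{touch}.}
Let $v_j=-\partial_2\Psi^j$. On $Q=\{0<\xi_1<A,\ |\xi_2|>Y\}$ with $Y$ large, \eqref{inner} gives $|\Psi^j|\ge\frac12\xi_1|\xi_2|$. By Step~2 and \eqref{F}, $\Delta v_j=V_jv_j$ in $Q$ with $|V_j|\le C(\xi_1\xi_2)^{-2}$. We fix $Y$ so large that $g=\sqrt{\xi_1}\cosh(\xi_2/4A)$ satisfies $\Delta g<V_jg$ in $Q$.

By Step~2 and Schauder estimates, $\Psi^j\to\Psi$ in $\mathscr C^2$ on $[0,A]\times[-Y,Y]$. Step~1 then shows that $v_j\ge0$ on this rectangle for large $j$. Also $v_j\ge1$ for $\xi_1\ge A$. In $Q$ the quotient $v_j/g$ tends to zero at the wall and at infinity, since $v_j$ is $\mathscr C^1$, bounded and zero on the wall. It is nonnegative on the rest of $\partial Q$, and it cannot have a negative interior minimum. Hence $v_j\ge0$ everywhere.
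\end{proof}

\section{The steady Navier-Stokes system}\label{s5}

\begin{proof}[Proof of Theorem~\ref{main}]
The assertion on the existence of $I$ is Lemma~\ref{signH}. Fix $\epsilon$ and $\sigma$ as in Propositions~\ref{sup} and~\ref{strict}, and let $\nu$ be small.

\step1{For each $R\ge2R_1$ there is a $\sigma$-admissible solution with $t=1$ and $\delta<\epsilon$.}
Let $X=\mathscr C(\overline{\Omega\cap B_R})$, its elements being extended by zero. With $(t,g,\Gamma)\in[0,1]\times X\times I$ we associate the field $u=U_\Gamma+t\,\mathcal Bg$. Let $\mathcal U$ be the set of triples for which
$$
\Gamma\in{\rm int}\,I,\qquad\|g\|_\infty<M+1,\qquad\|g\|_2<1,\qquad\delta<\epsilon,
$$
and \eqref{mono} is strict everywhere. It is bounded and open in $[0,1]\times X\times\R$. On $\overline{\mathcal U}$, Lemma~\ref{linear} provides $\omega$ and $J$, and we set
$$
\mathcal T_t(g,\Gamma)=\bigl(t\,\omega|_{B_R},\ \Gamma-J\bigr).
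$$
For fixed $\nu$ and $R$, elliptic estimates bound $u$, and then $\omega$, in $\mathscr C^{1/2}$ on bounded sets. Together with interior estimates and the uniqueness in Lemma~\ref{linear}, this shows that $\mathcal T$ is continuous and compact.

A fixed point in $\overline{\mathcal U}$ satisfies \eqref{approx}, $J=0$ and $\int\theta\omega^2=\|g\|_2^2\le1$. It is therefore $\sigma$-admissible. We have $\|g\|_\infty\le M$ by \eqref{exp}. Proposition~\ref{sup} gives $\delta<\epsilon$ and $\|g\|_2<1$. Proposition~\ref{layer} gives $H(\Gamma)=o(1)$, so $\Gamma\notin\partial I$. By Proposition~\ref{strict}, \eqref{mono} is strict. Thus for $\nu\le\nu_0$, with $\nu_0$ independent of $R$, there is no fixed point on the relative boundary of $\mathcal U$. The Leray-Schauder degree of ${\rm Id}-\mathcal T_t$ on the section $\mathcal U_t$ is then independent of $t$.

For $t=0$ we have $u=U_\Gamma$. The section $\mathcal U_0$ is the product of a convex neighbourhood of $0$ with ${\rm int}\,I$, and $({\rm Id}-\mathcal T_0)(g,\Gamma)=(g,J(\Gamma))$. By Proposition~\ref{layer}, $J$ has opposite signs at the endpoints of $I$. The degree is therefore $\pm1$, and $\mathcal T_1$ has a fixed point.

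\step2{Passage to the limit $R\to\infty$.}
For fixed $\nu$, the bounds \eqref{exp}, \eqref{Sch} and \eqref{delta} do not depend on $R$, and neither does the bound $H(\Gamma)=o(1)$. By elliptic regularity, a subsequence of $(u,\omega,\Gamma)$ converges to some $(u_\nu,\omega_\nu,\Gamma_\nu)$, in $\mathscr C^\infty$ on compact subsets of $\overline\Omega$. The limit satisfies the same bounds, hence \eqref{rate}. It also satisfies ${\rm curl}\,u_\nu=\omega_\nu$, the Robin condition and $J=0$. By \eqref{Phi} it solves (RNS).

The vorticities are bounded in $L^{7/4}\cap L^\infty$, and the kernel of $\mathcal B$ belongs to $L^{7/3}$ at infinity. Hence $u_\nu=U_{\Gamma_\nu}+\mathcal B\omega_\nu$, and $u_\nu\to e_1$ uniformly at infinity. Cut off $\mathcal B\omega_\nu$ near the obstacle. The resulting field vanishes at infinity and has its divergence and curl in $L^{7/4}\cap L^\infty(\R^2)$. The Calder\'on-Zygmund inequality then gives $\nabla u_\nu\in L^2(\Omega)$.

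\step3{The force.}
We multiply (NS) by $u_\nu-e_1$ and integrate with a cutoff at radius $\rho$. The terms due to the cutoff are bounded by
$$
\frac C\rho\int_{\rho<|x|<2\rho}|u_\nu-e_1|\bigl(|u_\nu-e_1|+|p_\nu|+|\nabla u_\nu|\bigr),
$$
which tends to zero as $\rho\to\infty$, by $(iv)$. Using (Nbc), and integrating by parts once more, we obtain
$$
\frac{\mathcal F_1}\nu=2\int_\Omega|Du_\nu|^2+\int_{\partial\Omega}\alpha|u_\nu|^2=\int_\Omega\omega_\nu^2+\int_{\partial\Omega}\beta|u_\nu|^2 .
$$
The right-hand side is the Robin-Stokes form of \cite{MO}. The drag formula now follows from \eqref{delta}.

Near the obstacle, $\nabla\Phi$ is bounded by \eqref{Phi} and \eqref{Sch}, and it tends to zero in distributions as $\nu\to0$. So the oscillation of $\Phi$ on $\partial\Omega$ tends to zero. Interpolation between \eqref{Sch} and \eqref{rate} shows that $\nu\nabla u_\nu\to0$ on $\partial\Omega$. Therefore
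$$
\mathcal F=\frac12\int_{\partial\Omega}|U_{\Gamma_\nu}|^2\,n\dd l+o(1)=-\Gamma_\nu e_2+o(1),
$$
by the Kutta-Joukowski formula. This proves \eqref{force}.
\end{proof}

\begin{remark}
Let $\mathcal O$ be the unit disc and let $\alpha\ge0$ be constant. The two arcs between the stagnation points have lengths $2a$ and $2b$, with $a+b=\pi$. At distance $s$ from $P_1$, the speeds on them are $4\sin\frac s2\sin(a-\frac s2)$ and $4\sin\frac s2\sin(b-\frac s2)$. If $a>b$, their ratio $k(s)$ increases from $1$, so the ratio of the two values of $d_\Gamma$ is at most $k(s)$. The longer arc then dominates in \eqref{H}. Thus $\Gamma=0$ is the only zero of $H$. It follows that $u_\nu\to U_0$ uniformly and that the drag is $4\pi(2+\alpha)\nu+o(\nu)$.
\end{remark}

\end{document}
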